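\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sref}[1]{\S~\ref{sec:#1}}
\newcommand{\tref}[1]{Theorem~\ref{thm:#1}}
\newcommand{\lref}[1]{Lemma~\ref{lem:#1}}
\newcommand{\nib}{\medskip\noindent$\bullet$\ \ }

\begin{document}
\title[Solid-on-solid mixing time]{Mixing time and cutoff for the\\
solid-on-solid Markov chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

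\begin{abstract}
A solid-on-solid interface is a random sequence of $L$ integer heights, and
its Glauber dynamics changes one height at a time by $\pm1$.  We prove that
in a box of size $L$ this chain has a cutoff at time $L^2\log L/(2\pi^2D)$,
where $D$ is given by a Green-Kubo formula.  The result holds at every
temperature, for Metropolis and heat-bath rates, and with or without a wall at
the level of the endpoints.  For heat-bath rates $2D=1-1/\cosh\beta$.
Previously the mixing time was known only up to a power of $\log L$.  The
proof extends Wilson's use of Fourier modes and monotone coupling to a chain
whose Fourier modes are not eigenfunctions.
\end{abstract}

\maketitle

\section{Introduction}

We carry the method of \citet{wilson}, a sinusoidal displacement function used
together with a monotone coupling, over to a chain with nonlinear drift, with
the following results:

\nib
A solid-on-solid (SOS) interface is a sequence of integer heights
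$h_0,\dots,h_L$ with $h_0=h_L=0$, weighted by
$\exp(-\beta\sum_x|h_x-h_{x-1}|)$.  It is the standard simplified model of a
phase boundary in the planar Ising model.  In its Glauber dynamics each height
moves up or down by one, at a rate of order one, below a ceiling at $L$ and
above a floor which we allow to be anywhere from $-L$ to $0$.  The mixing time
is at least of order $L^2$.  \citet{ms} proved an upper bound of
$L^{5/2}(\log L)^{O(1)}$, and \citet*{cmt} lowered it to $L^2(\log L)^{O(1)}$.
To our knowledge the correct power of the logarithm, and the existence of a
cutoff, have remained open.  We settle both questions (\tref{main}): the
distance from stationarity falls from $1-o(1)$ to $o(1)$ at time
$$\frac{1+o(1)}{2\pi^2D}\,L^2\log L\ .$$

\nib
The constant $D$ depends on $\beta$ and on the rates, but not on the floor.
It is the mobility of the interface, in the sense of \citet{spohn}, divided by
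the variance of one increment.  For heat-bath rates it has a closed form.  For
Metropolis rates we have only a variational formula, which at $\beta=1$
determines it to within $8\%$.  See Table~\ref{tbl:times}.

\nib
Along the way we show that the log-Sobolev constant of the chain in a strip of
length $\ell$ and height $H$ is $O(\ell^2+H^3)$ (\tref{lsi}), and we give a
short proof that the relaxation time without floor or ceiling is $O(\ell^2)$
(\tref{gap}).

\medskip
For lattice paths with steps $\pm1$, \citet{wilson} observed that the drift of
the height is its discrete Laplacian.  The lowest Fourier coefficient $\Phi$
therefore contracts at an exactly known rate, and this yields upper and lower
bounds of the same order.  Linearity of the drift also underlies the later
proofs of cutoff for lattice paths \citep{lacoin}, for lattice paths above a
wall \citep{yang}, for real-valued interfaces in which a whole column is
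resampled at once \citep*{cll}, and for the exclusion process on tori
\citep*{hks}.  Wilson's argument applies to the SOS model if whole columns are
resampled, and both \citet{ms} and \citet{cmt} use it in that form.  Passing
from column moves to $\pm1$ moves then costs extra factors, and no comparison
of this kind can be expected to find a constant that depends on the rates.

We work with the $\pm1$ moves directly.  After fixing notation in
\sref{prelim}, we state in \sref{sos} a contraction property: a sinusoidal
profile whose amplitude is well above $\sqrt L$ and well below $L$ decays as
the heat equation predicts.  The monotone coupling lets us apply this
property about $\log L$ times in succession, and both bounds on the mixing
time come out of this iteration.  We prove the contraction property in
\sref{disp}, by adding a local correction to $\Phi$.  The correction comes from
the nongradient method of \citet{varadhan} and \citet{quastel}; since our
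increments are unbounded we prove what we need of that method.  The two
functional inequalities are proved in \sref{ineq}, which depends only on
\sref{prelim} and on the coupling.  Some open questions are in \sref{conclude}.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.5}
\begin{tabular}{|r||c|c|}
\hline
& lower bound & upper bound\\
\hline\hline
earlier work & $\Omega(L^2)$ & $L^2(\log L)^{O(1)}$\\
\hline\hline
general rates & \multicolumn{2}{c|}{$\frac{1}{2\pi^2D}L^2\log L$}\\
\hline
heat-bath rates &
\multicolumn{2}{c|}{$\frac{\cosh\beta}{\pi^2(\cosh\beta-1)}L^2\log L$}\\
\hline
Metropolis rates, $\beta=1$ & $0.173\,L^2\log L$ & $0.188\,L^2\log L$\\
\hline
\end{tabular}
\medskip
\caption{Mixing time of the SOS chain, to leading order.  Time is continuous,
with order $L$ attempted moves per unit time.  In the last row there is a
cutoff, and the two numbers bracket its location.}
\label{tbl:times}
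\end{table}

\section{Preliminaries}\label{sec:prelim}

For a reversible chain with generator $\cL$ and stationary distribution $\nu$,
let $d(t)$ be the total variation distance from $\nu$ at time $t$, maximized
over starting states.  We write $\cE(u)=-\nu(u\cL u)$ and
$\Ent(f)=\nu(f\log f)-\nu(f)\log\nu(f)$.

Fix $\beta>0$ and put $q=e^{-\beta}$.  A path $h$ has increments
$\eta_x=h_x-h_{x-1}$ and weight $q^{\sum|\eta_x|}$.  Moving one height by
$\pm1$ changes $\sum|\eta_x|$ by some $\Delta\in\{-2,0,2\}$.  Such a move is
made at rate $\varphi(\Delta)$, unless it would cross a floor or ceiling.  We
assume that
\begin{equation}\label{eq:rates}
0<\varphi(2)=q^2\varphi(-2)\qquad\text{and}\qquad
\varphi(2)\le\varphi(0)\le\varphi(-2)\ .
\end{equation}
The first condition gives reversibility and the second gives monotonicity.
The main examples are the Metropolis rates $\min(1,q^\Delta)$ and the heat-bath
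rates $q^\Delta/(1+q^\Delta)$.  Positive constants $c,C$ depend only on $\beta$
and $\varphi$.  Constants $c',C'$ may also depend on parameters and functions
that have been fixed earlier in the argument.

Under the measure $\mu$ the increments are independent, with
$\mu(\eta_x=k)\propto q^{|k|}$.  Their variance is
$$\chi=\frac{1}{\cosh\beta-1}\ .$$
We write $\|\cdot\|$ for the norm of $L^2(\mu)$.  A function is \emph{local} if
it depends on finitely many increments, and $\tau_x$ shifts functions, so that
$\tau_x\eta_0=\eta_x$.  Raising $h_x$ by one replaces $\eta$ with
$r_x\eta=\eta+e_x-e_{x+1}$.  Let $c_x$ be the rate of this move, let
$\nabla_xu=u\circ r_x-u$, and let $\nabla_x^*$ be the adjoint of $\nabla_x$ in
$L^2(\mu)$.  Since $r_x$ changes weights by a factor of at most $q^{-2}$, both
operators are bounded on $L^2(\mu)$ and on bounded functions.  In the absence
of walls, detailed balance gives $\cL u=-\sum_x\nabla_x^*(c_x\nabla_xu)$.  In
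all cases $\cE(u)=\sum_x\nu(c_x(\nabla_xu)^2)$, with forbidden moves omitted,
and $c\le c_x\le C$.

We use three standard estimates.  The first concerns random walk.  If
$|N|\le\ell$ and $0\le s\le\ell$, then
\begin{gather}
\mu(h_\ell-h_0=N)\ge c\,\ell^{-1/2}e^{-CN^2/\ell}\ ,\label{eq:llt}\\
\mu\Big(\max_{0\le x\le\ell}|h_x-h_0-xN/\ell|\ge s\ \Big|\ h_\ell-h_0=N\Big)
\le Ce^{-cs^2/\ell}\ .\label{eq:bridge}
\end{gather}
To see these, tilt the increments exponentially so that their mean is $N/\ell$.
The local central limit theorem gives \eqref{eq:llt}, and it shows that each
half of the bridge has bounded density with respect to the tilted walk, to
which the exponential maximal inequality applies.

The second is a form of Bernstein's inequality.  Suppose the increments are
indexed by $\Z/n\Z$, that $Z_x$ is a mean-zero function of the $K$ increments
in the translate by $x$ of a fixed interval, that the $Z_x$ have uniformly
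exponential tails, and that $K\sum_x\|Z_x\|^2\le vn$.  Then for large $n$
\begin{equation}\label{eq:bern}
\mu\Big(\Big|\sum_xZ_x\Big|\ge s\Big)\le2e^{-s^2/(8vn)}
\qquad\text{for }0\le s\le c'n\ ,
\end{equation}
where $c'$ depends on $v$, $K$, and the tail bound.  Indeed, the terms split
into $2K$ classes, each consisting of independent terms, so by H\"older's
inequality $\log\mu(e^{\theta\sum Z_x})\le
\theta^2vn+C'|\theta|^3n\le2\theta^2vn$ for small $\theta$.

The third is hypercontractivity \citep{gross,dsc}.  Suppose that a finite
reversible chain satisfies $\Ent(u^2)\le\Lambda\cE(u)+b\,\nu(u^2)$ for all $u$,
where $b\ge0$.  Then its density $f_t$ with respect to $\nu$ satisfies
\begin{equation}\label{eq:gross}
\log\|f_t\|_{L^2(\nu)}\le2e^{-4t/\Lambda}\log\|f_0\|_{L^2(\nu)}+b/2\ .
\end{equation}
For if $p(s)=1+e^{4(s-t)/\Lambda}$, Gross's computation bounds the derivative
of $\log\|f_s\|_{p(s)}$ by $bp'/p^2$, while H\"older's inequality gives
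$\log\|f_0\|_p\le2(p-1)\log\|f_0\|_2$.

\section{Solid-on-solid Markov chain}\label{sec:sos}

Let $R=R(L)$ be any integer between $0$ and $L$.  The \emph{box chain} runs on
the paths with $h_0=h_L=0$ and $-R\le h_x\le L$.  Its stationary distribution
$\nu$ is proportional to the weight.  For a local function $F$ let
$\Gamma F=\sum_{y\in\Z}\nabla_0\tau_yF$, which is a finite sum.  Define the
mobility $m$ and the diffusion constant $D$ by
\begin{equation}\label{eq:D}
m=\inf_F\mu\big(c_0(1+\Gamma F)^2\big)\ ,\qquad D=m/\chi\ ,
\end{equation}
where $F$ ranges over bounded local functions.  We check in \sref{mobility}
that $D>0$.

\begin{theorem}\label{thm:main}
Let $\beta>0$, let the rates satisfy \eqref{eq:rates}, and put
$t_*=L^2\log L/(2\pi^2D)$.  For every $\eps\in(0,1)$ and every choice of
$R(L)$, the box chain satisfies
$$d((1-\eps)t_*)\to1\qquad\text{and}\qquad d((1+\eps)t_*)\to0
\qquad\text{as }L\to\infty\ .$$
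\end{theorem}

\subsection{Contraction property}

We compare the box chain with a chain that has no boundary.  A state of the
\emph{periodic chain} of period $n$ is a path $(g_x)_{x\in\Z}$ whose increments
are $n$-periodic.  There is no floor or ceiling, and a move at $x$ is made
simultaneously at all sites of $x+n\Z$.  The quantity $N=g_n-g_0$ is conserved,
and the increments form a Markov chain that is reversible with respect to
$\mu$.

All of our chains can be run with the same randomness.  Give each site two
Poisson clocks of rate $\varphi(-2)$, one proposing up moves and one proposing
down moves.  Each ring carries a uniform mark in $[0,\varphi(-2)]$, and a legal
move is made when the mark is at most $\varphi(\Delta)$.  Two ordered paths
could lose their order only at a site where they agree.  At such a site, by
\eqref{eq:rates}, the upper path has at least as large an up rate and at most
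as large a down rate.  So order is preserved.  In particular, stationary
distributions increase stochastically with the endpoints, floor, and ceiling.
For the box chain $h$ and a periodic chain $g$ with $n\ge L$, the same
reasoning gives two comparisons on the sites $0,\dots,L$:
\begin{itemize}
\item[(U)] If $h\le g$ initially, then $h\le g$ for as long as $g\ge0$ on these
sites.
\item[(L)] If $h\ge g$ initially, then $h\ge g$ for as long as $g\le L$ on these
sites and $g_0,g_L\le0$.
\end{itemize}

The next lemma takes the place of an exact eigenfunction.  Its proof is in
\sref{disp}.

\begin{lemma}\label{lem:contract}
Let $\psi(z,t)$ solve $\partial_t\psi=D\,\partial_z^2\psi$, where
$\psi(\cdot,0)$ is a real trigonometric polynomial of period $1$, and let
$T,\delta>0$.  There are $\rho\in(0,1/4)$ and $C'$ with the following property.
If $n$ is large and $\sqrt n\log n\le A\le\rho n$, then the periodic chain of
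period $n$ has a random initial state for which, with probability at least
$1-C'/\log^2n$,
$$|g_x(t)-A\psi(x/n,t/n^2)|\le\delta A\qquad
\text{for all }0\le x\le n\text{ and }0\le t\le Tn^2\ .$$
\end{lemma}

We shall divide time into rounds, and start a fresh periodic chain in each
round.  There will be $O(\log L)$ rounds, so with probability $1-o(1)$ the
conclusion of the lemma holds in all of them.  The idea of trapping the
interface under a sequence of shrinking caps is from \citet{cmt}.  The
iteration ends at the amplitude
$$A_*=\lceil\sqrt L\log^2L\rceil\ .$$

\subsection{Upper bound}

Once the interface is thin we appeal to the following lemma, which is proved in
\sref{thin}.

\begin{lemma}\label{lem:thin}
Consider the chain with $h_0=h_L=0$, ceiling $2A_*$, and floor anywhere in
$[-2A_*,0]$.  For every $\eps>0$ it satisfies $d(\eps L^2\log L)\to0$.
\end{lemma}

\begin{proof}[Proof of the upper bound in \tref{main}]
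All estimates below are uniform in the starting state.  We first show that
$\max h$ falls below any fixed positive multiple of $L$ in time $O(L^2)$.
Apply \lref{contract} with $\psi(z,0)=\cos2\pi z$, $\delta=1/20$, and
$e^{-4\pi^2DT}=1/8$.  Let $n=KL$, where the fixed integer $K$ satisfies
$K\ge2/\rho$ and $\cos(2\pi/K)\ge19/20$.  If $h\le B$ with $A_*\le B\le L$,
take $A=2B$.  On the sites $0,\dots,L$ the periodic chain starts above $B$,
stays positive, and is below $B/2$ at time $Tn^2$.  By (U), each such round
halves our bound on $h$.

Next, as in \citet{wilson}, we use a cosine of frequency slightly less than
$\pi$, so that it is positive at the endpoints.  Fix $\kappa<\pi$ and
$\delta\le1/3$ such that
$$\vartheta=\frac{1+\delta}{1-\delta}\,e^{-D\kappa^2}\qquad\text{satisfies}\qquad
\log(1/\vartheta)>\frac{D\pi^2}{1+\eps/2}\ ,$$
and let $\Psi_x=\cos(\kappa(x/L-1/2))$, which is at least $\cos(\kappa/2)>0$
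for $0\le x\le L$.  Apply \lref{contract} with $n=\lceil2\pi L/\kappa\rceil$,
$\psi(z,0)=\cos(2\pi z-\kappa/2)$, $T=1$, and a small enough tolerance.  We get
a $\rho_1>0$ such that whenever $A_*\le A\le2\rho_1L$, except with probability
$O(1/\log^2L)$,
$$1-\delta\le\frac{g_x(t)}{Ae^{-D\kappa^2t/L^2}\Psi_x}\le1+\delta
\qquad\text{for }0\le x\le L,\ 0\le t\le L^2\ .$$
Suppose that $h\le B\Psi$ at the start of a round of duration $L^2$, where
$A_*\le B\le\rho_1L$.  Take $A=B/(1-\delta)$.  By (U), $h\le2B$ throughout the
round, and $h\le\vartheta B\Psi$ at its end.  So the next round can begin with
$\max(\vartheta B,A_*)$ in place of $B$.

By the first paragraph we can begin with $B=\rho_1L$ after time $O(L^2)$.  We
reach $B=A_*$ within $\log L/(2\log(1/\vartheta))$ rounds, hence before time
$t_0=(1+\eps/2)t_*$, and we then continue with $B=A_*$.  The same argument with
signs reversed and (L) in place of (U) bounds $h$ from below.  Thus with
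probability $1-o(1)$,
\begin{equation}\label{eq:flat}
\max_x|h_x(t)|\le2A_*\qquad\text{for all }t_0\le t\le(1+\eps)t_*\ .
\end{equation}
Taking a stationary start, we see that also
\begin{equation}\label{eq:eqflat}
\nu\big(\max_x|h_x|\le2A_*\big)\to1\ .
\end{equation}

On the event \eqref{eq:flat}, from time $t_0$ to time $(1+\eps)t_*$ the box
chain coincides with the chain that has ceiling $2A_*$ and floor
$-\min(R,2A_*)$.  By \lref{thin} the latter chain comes within $o(1)$ of its
stationary distribution in this time.  That distribution is $\nu$ conditioned
on the event in \eqref{eq:eqflat}, so it is within $o(1)$ of $\nu$.
\end{proof}

\subsection{Lower bound}

A barrier from below cannot be positive at the endpoints, so the error in
\lref{contract} is no longer small relative to the barrier everywhere.  We
compensate with a small multiple of a faster mode.

\begin{proof}[Proof of the lower bound in \tref{main}]
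Let $\vartheta_0=e^{-D\pi^2}$, and fix
$\vartheta\in(\vartheta_0^4,\vartheta_0)$ with
$\log(1/\vartheta)<D\pi^2/(1-\eps)$.  For small $\alpha\in(0,1)$ let
$$\Psi(z,t)=\vartheta_0^{\,t}\sin\pi z-\alpha\,\vartheta_0^{4t}\cos2\pi z\ .$$
This solves the heat equation and is negative at $z=0$ and $z=1$.  Moreover
$$\Psi(z,1)-\vartheta\Psi(z,0)
=(\vartheta_0-\vartheta)\sin\pi z+\alpha(\vartheta-\vartheta_0^4)\cos2\pi z\ .$$
On $[0,1]$ we have $\sin\pi z\ge1/\sqrt2$ wherever $\cos2\pi z\le0$.  So if
$\alpha$ is small, the right-hand side is at least some $3\delta>0$ on $[0,1]$.

Apply \lref{contract} with $n=2L$ and $\psi(z,t)=\Psi(2z,4t)$, and lower the
resulting path by $\lceil\delta A\rceil$.  For $A_*\le A\le\rho L$ this gives a
periodic chain for which, except with probability $O(1/\log^2L)$,
$$-3\delta A\le g_x(t)-A\Psi(x/L,t/L^2)\le0
\qquad\text{for }0\le x\le L,\ 0\le t\le L^2\ .$$
If $h_x\ge A\Psi(x/L,0)$ for all $x$ at the start of a round of duration $L^2$,
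then (L) applies, and $h_x\ge\vartheta A\Psi(x/L,0)$ for all $x$ at its end.

The top path satisfies this hypothesis with $A=\rho L$.  Since
$\Psi(1/2,0)>1$, after $\lfloor\log(\rho L/3A_*)/\log(1/\vartheta)\rfloor$
rounds we have $h_{\lfloor L/2\rfloor}\ge3A_*$ with probability $1-o(1)$.  For
large $L$ these rounds last longer than $(1-\eps)t_*$.  Now use
\eqref{eq:eqflat} and the fact that $d(t)$ is nonincreasing.
\end{proof}

\subsection{Intuition}

The free energy of an interface of small slope $s$ exceeds that of a flat one
by about $s^2/(2\chi)$ per site, so a gently curved interface feels a force
$h''/\chi$.  It responds with velocity $m$ times the force, which accounts for
the heat equation.  The mobility can be less than the mean jump rate
$\mu(c_0)$, because a move tends to be undone by later moves nearby, and the
function $F$ in \eqref{eq:D} records this effect.  The slowest mode decays at
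rate $\pi^2D/L^2$, and it has to shrink from $L$ to the size $\sqrt L$ of the
equilibrium fluctuations.  A floor at $0$ is hardly felt until then, which is
why it does not affect the constant.

\section{The corrected displacement function}\label{sec:disp}

In this section we prove \lref{contract}.  We call an expression
$\sum_x\nabla_x^*X_x$ a \emph{divergence}, and we call $(X_x)$ its \emph{flux}.
The time integral of a divergence is small when the flux is small.  Our aim is
to write the drift of a corrected Fourier mode as a multiple of that mode, plus
a divergence with small flux, plus a small remainder.  For background on this
strategy see \citet[Chapter~7]{kl}.

\subsection{The mobility}\label{sec:mobility}

Let $w(k)=q^{-1}$ for $k\ge1$ and $w(k)=q$ for $k\le0$, and put
$w_x=w(\eta_x)$.  Then $\mu(w_xu)=\mu(u(\eta+e_x))$ for local $u\in L^2(\mu)$.
It follows that
\begin{equation}\label{eq:w}
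\mu(w_x)=1\ ,\qquad\mu(w_x\eta_x)=1\ ,\qquad\nabla_x^*w_{x+1}=w_x-w_{x+1}\ .
\end{equation}

\begin{proposition}\label{prop:m}
We always have $m>0$.  For heat-bath rates $m=1/(2\cosh\beta)$.  For Metropolis
rates
$$\frac{(1+q)^2}{2+2q\cosh^2\beta}\le m\le\frac{2q}{1+q}\ .$$
\end{proposition}

\begin{proof}
By \eqref{eq:w} and translation invariance,
$\mu(w_1\Gamma F)=\sum_x\mu(F\,(w_x-w_{x+1}))=0$.  By reflection the same holds
with $w(-\eta_0)$ in place of $w_1$.  So $I=[w(\eta_1)+w(-\eta_0)]/2$ satisfies
$\mu(I(1+\Gamma F))=1$ for every $F$.  The Cauchy-Schwarz inequality and the
choice $F=0$ give
$$1/\mu(I^2/c_0)\le m\le\mu(c_0)\ .$$
The up move at $0$ has $\Delta=2,0,-2$ with probabilities proportional to
$1,2q,q^2$, and in these cases $I=q,\cosh\beta,q^{-1}$.  For heat-bath rates
$c_0=I/(2\cosh\beta)$, so the two bounds agree.  For Metropolis rates they are
the stated ones.
\end{proof}

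This gives the constants in Table~\ref{tbl:times}.  Mobility calculations of
this kind go back to \citet{spohn}.

Given $\eps>0$, choose a bounded local $F$ with
$\mu(c_0(1+\Gamma F)^2)\le m+\eps^2$, and put
$$J_x=\tau_x\big(c_0(1+\Gamma F)\big)\ .$$
In $L^2(c_0\mu)$, let $\xi$ be the projection of $1$ onto the orthogonal
complement of the functions $\Gamma U$, with $U$ bounded and local.  Then
$\langle\xi,\xi\rangle=\langle\xi,1\rangle=m$, and by Pythagoras $1+\Gamma F$
is within $\eps$ of $\xi$.  Taking inner products with $1$ and with $\Gamma U$,
we get
\begin{equation}\label{eq:J}
|\mu(J_x)-m|\le C\eps\ ,\qquad
\Big|\sum_x\mu(J_x\nabla_xU)\Big|\le C\eps\sum_x\|\nabla_xU\|\ .
\end{equation}
By approximation the second bound holds for every local $U\in L^2(\mu)$.

\subsection{Two replacement lemmas}

The first is a version of the Boltzmann-Gibbs principle of \citet{br}.

\begin{lemma}\label{lem:bg}
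Let $\zeta$ be a local function of at most linear growth, with $\mu(\zeta)=0$
and $\sum_x\mu(\zeta\eta_x)=0$.  For every $\eps>0$ we can write
$$\zeta=\sum_y\nabla_y^*B_y+Z\ ,$$
where the sum is finite, each $B_y$ is bounded and local, and $Z$ is a
mean-zero function of $K$ consecutive increments, for some $K$ with
$K\|Z\|^2\le\eps^2$.
\end{lemma}

\begin{proof}
Say $\zeta$ depends on $\eta_1,\dots,\eta_k$, and let $K$ be a large multiple
of $k$.  Let $N_K=\eta_1+\dots+\eta_K$, let $P_K$ be its law, and let
$\zeta_K=\mu(\zeta\mid N_K)$.  A function of $\eta_1,\dots,\eta_K$ is orthogonal
to the ranges of $\nabla_1^*,\dots,\nabla_{K-1}^*$ exactly when it is a function
of $N_K$.  Hence $\zeta-\zeta_K$ is an $L^2$-limit of sums
$\sum_{y=1}^{K-1}\nabla_y^*B_y$, with each $B_y$ a bounded function of these
increments.  Such sums have mean zero.  It remains to show that
$K\|\zeta_K\|^2\to0$.

On the event $N_K=N$ we have $\zeta_K=\mu\big(\zeta\,P_{K-k}(N-N_k)\big)/P_K(N)$.
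By Fourier inversion the second differences of $P_{K-k}$ are $O(K^{-3/2})$.
Since $\zeta$ is orthogonal to $1$ and to $N_k$, the numerator is
$O(K^{-3/2})$.  So by \eqref{eq:llt}, for each fixed $s$ we have
$\zeta_K=O(1/K)$ when $|N_K|\le s\sqrt K$.  By exchangeability $\zeta_K$ is also
the conditional mean of an average of $K/k$ independent copies of $\zeta$, so
$\mu(\zeta_K^4)\le C'/K^2$.  By the Cauchy-Schwarz and Chebyshev inequalities,
$\limsup K\|\zeta_K\|^2\le C'/s$, and $s$ is arbitrary.
\end{proof}

The second lemma replaces the flux $J_x$ by $mw_{x+1}$.  Let
$\omega(x)=\max(\ell-|x|,0)/\ell^2$, so that $\sum_x\omega(x)=1$.

\begin{lemma}\label{lem:flux}
Let $\eps$ and $J$ be as in \sref{mobility}.  If $\ell$ is large enough, there
are bounded local functions $W_x$, for $|x|<2\ell$, such that
$$\sum_x\omega(x)\nabla_x^*(J_x-mw_{x+1})=\sum_x\nabla_x^*W_x
\qquad\text{and}\qquad\ell\sum_x\|W_x\|^2\le C\eps^2\ .$$
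\end{lemma}

The proof localizes a test function by conditional expectation, as in
\citet{varadhan}, and averages over the size of the window, a device used by
\citet*{ggm}.

\begin{proof}
Let $\cF_k$ be generated by the increments $\eta_x$ with $-k<x\le k$.  For
$|x|<k$ the operator $\nabla_x$ commutes with conditioning on $\cF_k$.  Put
$W^0_x=\omega(x)(J_x-mw_{x+1})$, which is $\cF_{2\ell}$-measurable for large
$\ell$.  In this proof $C'$ does not depend on $\ell$.  We claim that for large
$\ell$, every bounded $\cF_{2\ell}$-measurable $u$ satisfies
\begin{equation}\label{eq:dual}
\sum_{|x|<2\ell}\|\nabla_xu\|^2\le\ell\qquad\Longrightarrow\qquad
\Big|\sum_x\mu(W^0_x\nabla_xu)\Big|\le C\eps\ .
\end{equation}

The claim implies the lemma.  Regard a family $(W_x)_{|x|<2\ell}$ of
$\cF_{2\ell}$-measurable functions as a function on the edges $(\eta,r_x\eta)$
of a graph on $\Z^{4\ell}$, with squared norm $\sum_x\|W_x\|^2$.  Each cycle of
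the graph gives a finitely supported family with zero divergence.  A family
orthogonal to all of these sums to zero around every cycle, so it is the
gradient of a function.  By truncation it is then a limit of gradients of
bounded functions.  Thus \eqref{eq:dual} says that $W^0$ is within
$C\eps\ell^{-1/2}$ of the closed span of the cycles.  We obtain $W$ by
subtracting a suitable finite combination of cycles from $W^0$.

To prove the claim, let $N$ be the sum of the $4\ell$ increments, and replace
$u$ with $(u-\mu(u\mid N))1_{|N|\le4\ell}$.  This multiplies each $\nabla_xu$,
$|x|<2\ell$, by the indicator, so it changes the sum to be bounded by at most
$C'\mu(|N|>4\ell)^{1/2}=o(1)$.  By \tref{gap} we now have $\|u\|^2\le C\ell^3$.

Next we remove the linear part of $u$.  Let
$$\alpha_x=\mu\big((w_x-1)u\big)\ ,\qquad v=u-\sum_x\alpha_x\eta_x\ .$$
Bessel's inequality gives $\sum\alpha_x^2\le C\|u\|^2$.  By \eqref{eq:w},
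$\nabla_xv=\nabla_xu-\mu(w_{x+1}\nabla_xu)$.  Therefore
\begin{equation}\label{eq:v}
\|v\|^2\le C\ell^3\ ,\qquad\sum_{|x|<2\ell}\|\nabla_xv\|\le C\ell\ ,\qquad
\mu\big((w_x-1)v\big)=0\quad\text{for all }x\ .
\end{equation}
Also
$$\mu\big((J_x-mw_{x+1})\nabla_xu\big)
=\mu(J_x\nabla_xv)+\big(\mu(J_x)-m\big)\,\mu(w_{x+1}\nabla_xu)\ .$$
By \eqref{eq:J} the last term contributes at most $C\eps$ when summed against
$\omega$.  So it suffices to show that
\begin{equation}\label{eq:goal}
\Big|\sum_{k=1}^{\ell}\sum_{|x|<k}\mu(J_x\nabla_xv)\Big|\le C\eps\ell^2\ .
\end{equation}

Let $U_k=\mu(v\mid\cF_k)$.  Then $\nabla_xU_k=\mu(\nabla_xv\mid\cF_k)$ for
$|x|<k$, and $\nabla_xU_k=0$ for $|x|>k$.  For $|x|=k$, comparison with
$U_{k+1}$ gives
$$\|\nabla_xU_k\|\le\|\nabla_xv\|+C\|U_{k+1}-U_k\|\ .$$
Martingale increments are orthogonal, so
$\sum_{k\le\ell}\|U_{k+1}-U_k\|\le\sqrt\ell\,\|v\|\le C\ell^2$.  Hence
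$\sum_{k\le\ell}\sum_x\|\nabla_xU_k\|\le C\ell^2$, and \eqref{eq:J} gives
\begin{equation}\label{eq:Uk}
\Big|\sum_{k=1}^\ell\sum_{|x|\le k}\mu(J_x\nabla_xU_k)\Big|\le C\eps\ell^2\ .
\end{equation}

We compare \eqref{eq:Uk} with \eqref{eq:goal}.  A term with $|x|<k$ is the same
in both sums when $J_x$ is $\cF_k$-measurable.  For each $x$ there are at most
$C'$ other values of $k>|x|$, so by \eqref{eq:v} these terms differ by at most
$C'\ell$ in total.

There remain the terms with $x=\pm k$.  We treat $x=k$, the other case being
symmetric.  Let $\zeta$ be the conditional mean of $\nabla_0^*J_0$ given
$(\eta_y)_{y\le0}$.  It is bounded, local, and has mean zero.  For $k\ge C'$ we
have $\mu(J_k\nabla_kU_k)=\mu(v\,\tau_k\zeta)$, and for smaller $k$ both sides
are at most $C'\ell^{3/2}$ in size.  By \eqref{eq:v} we may subtract any
multiple of $w_0-1$ from $\zeta$, and by \eqref{eq:w} we can choose the
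multiple so that \lref{bg} applies.  Translates of the resulting $Z$ at
distance $K$ or more are independent, so
$\|\sum_{k\le\ell}\tau_kZ\|^2\le2\eps^2\ell$.  Thus
$$\Big|\sum_{k=1}^\ell\mu(v\,\tau_k\zeta)\Big|
\le C'\sum_{|x|<2\ell}\|\nabla_xv\|+\eps\sqrt{2\ell}\,\|v\|
\le C'\ell+C\eps\ell^2\ .$$
This proves \eqref{eq:goal} for large $\ell$.
\end{proof}

\subsection{Drift of a Fourier mode}

Consider the periodic chain, and let $\bar g_x=g_x-xN/n$, which is periodic.
Fix an integer $j\ge0$, and let $G(x)$ be $\cos(2\pi jx/n)$ or
$\sin(2\pi jx/n)$.  The displacement function and its correction are
\begin{equation}\label{eq:Phi}
\Phi=\frac1n\sum_{x\in\Z/n\Z}G(x)\bar g_x\ ,\qquad
\Xi=\frac1n\sum_{x\in\Z/n\Z}G(x)\tau_xF\ .
\end{equation}
Note that $|\Xi|\le\|F\|_\infty$.

\begin{lemma}\label{lem:drift}
Let $\eps$ and $F$ be as in \sref{mobility}, and let
$\gamma=2D(1-\cos(2\pi j/n))$.  For large $n$,
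$$\cL(\Phi+\Xi)=-\gamma\Phi+\frac{\cX}{n}+\frac{\cZ}{n^2}\ ,\qquad
\cX=\sum_x\nabla_x^*X_x\ ,\qquad\cZ=\sum_xb_x\tau_xZ\ .$$
Here $X_x$ depends on the increments within distance $C'$ of $x$, with
$|X_x|\le C'$ and $\|X_x\|\le C\eps$.  The numbers $b_x$ satisfy
$|b_x|\le Cj$, and $Z$ is a fixed mean-zero function of $K$ consecutive
increments, with exponential tails and $K\|Z\|^2\le\eps^2$.
\end{lemma}

\begin{proof}
Fix $\ell$ and $W$ as in \lref{flux}.  Write $O_x$ for any function of the
increments within distance $C'$ of $x$ that is bounded by $C'/n$.  Since $G$
changes by $O(1/n)$ per site, $nc_x\nabla_x(\Phi+\Xi)=G(x)J_x+O_x$.  Using
\eqref{eq:w},
\begin{equation}\label{eq:drift}
n\cL(\Phi+\Xi)=m\sum_xG(x)(w_{x+1}-w_x)
-\sum_x\nabla_x^*\big[G(x)(J_x-mw_{x+1})+O_x\big]\ .
\end{equation}
In the second sum we may replace $G(x)$ with $\sum_y\omega(y)G(x-y)$, at the
cost of another $O_x$.  Applying the translates of \lref{flux} turns that sum
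into
$$\sum_x\nabla_x^*\Big[\sum_yG(x-y)\tau_{x-y}W_y+O_x\Big]\ .$$
This flux has norm at most $\sum_y\|W_y\|+C'/n\le C\eps$ at each site.

For the first sum in \eqref{eq:drift}, apply \lref{bg} to $w_0-1-\eta_0/\chi$,
as \eqref{eq:w} permits.  This gives
$$w_x=1+\eta_x/\chi+\sum_y\nabla_{x+y}^*\tau_xB_y+\tau_xZ\ ,$$
where $Z+\eta_0/\chi$ is bounded.  Since $\eta_{x+1}-\eta_x$ is the discrete
Laplacian of $\bar g$, the linear term contributes $-n\gamma\Phi$.  After
summation by parts the coefficient of $w_x$ is $m(G(x-1)-G(x))$, which we call
$b_x/n$.  So the $B_y$ contribute a divergence with flux $O_x$, and $Z$
contributes $\cZ/n$.
\end{proof}

\subsection{Proof of the contraction property}

We estimate the error terms in equilibrium, strongly enough that the estimates
survive a change of measure.  This technique is from \citet*{kov}; see
\citet{gq} for its use at moderate deviation scales.

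\begin{proof}[Proof of \lref{contract}]
It suffices to prove the lemma with $C\delta$ in place of $\delta$.  We shall
choose an integer $M$, then $\eps$ and the functions in \lref{drift}, then
$\rho$, and finally take $n$ large.  Put $a^2=A^2/n$, so that
$\log^2n\le a^2\le\rho^2n$, and put $\delta'=\delta/M$.

\emph{The initial state.}  Let $g_0=\lfloor A\psi(0,0)\rfloor$, and let
$\eta_1,\dots,\eta_n$ be independent, with the law of $\eta_x$ exponentially
tilted to have mean $A[\psi(x/n,0)-\psi((x-1)/n,0)]$.  The tilts are $O(A/n)$.
So for small $\rho$, the density $f$ of the increments with respect to $\mu$
satisfies $\|f\|\le e^{C_\psi a^2}$, where $C_\psi$ depends only on $\psi$ and
$\beta$.  By Kolmogorov's inequality, except with probability $C'/a^2$,
\begin{equation}\label{eq:init}
|N|\le\delta'A\qquad\text{and}\qquad
|\bar g_x(0)-A\psi(x/n,0)|\le\delta'A\quad\text{for all }x\ .
\end{equation}

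Let $S=2C_\psi+4$.  Call an event concerning the increments \emph{negligible}
if its probability from a $\mu$-distributed start is at most
$C'n^4e^{-Sa^2}$.  By Cauchy-Schwarz, its probability from our initial state is
then at most $e^{-a^2}$ for large $n$.  The total jump rate is at most $Cn$, so
from a $\mu$-distributed start a set $E$ is visited by time $Tn^2$ with
probability at most $C'n^3\mu(E)$.

\emph{High frequencies.}  Let
$$k_M(y)=\frac1n\sum_{|j|<M}\Big(1-\frac{|j|}{M}\Big)e^{2\pi ijy/n}$$
be the Fej\'er kernel on $\Z/n\Z$.  It is nonnegative, sums to $1$, and
satisfies $\sum_yk_M(y)|y|^{1/2}\le C\sqrt{n/M}$, where $|y|\le n/2$.  The
difference $\bar g_x-\bar g_{x+y}$ is a linear combination of the increments,
with coefficients in $[-1,1]$ whose squares sum to at most $|y|$.  So
$\bar g_x-(k_M*\bar g)_x$ is such a combination with squares summing to at most
$Cn/M$.  If $\rho$ is small, \eqref{eq:bern} shows that its size exceeds
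$\delta A$ with $\mu$-probability at most $2e^{-cM\delta^2a^2}$.  Choose $M$ so
that $cM\delta^2\ge S$.  Then outside a negligible event,
\begin{equation}\label{eq:high}
|\bar g_x(t)-(k_M*\bar g(t))_x|\le\delta A
\qquad\text{for all }x\text{ and all }t\le Tn^2\ .
\end{equation}
By taking $M$ larger we ensure that $A\psi(x/n,t/n^2)$ satisfies the same
bound.

\emph{Low frequencies.}  Let $\Phi$ be one of the modes \eqref{eq:Phi} with
$j<M$.  By \lref{drift},
\begin{equation}\label{eq:dynkin}
\Phi(t)-\Phi(0)+\gamma\int_0^t\Phi\,ds
=\Xi(0)-\Xi(t)+Y_t+\frac1{n^2}\int_0^t\cZ\,ds+\frac1n\int_0^t\cX\,ds\ ,
\end{equation}
where $Y$ is a martingale with $Y_0=0$.  We show that each term on the right is
at most $2\delta'A$ in size for all $t\le Tn^2$.  For $\Xi$ this is clear.

The martingale is handled by a second moment bound.  The jumps of $\Phi+\Xi$
are at most $C'/n$ and occur at total rate at most $Cn$, so
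$E[Y_{Tn^2}^2]\le C'n$.  By Doob's inequality $\sup|Y_t|\le\delta'A$ except with
probability $C'/a^2$.

By \eqref{eq:bern}, for small $\rho$,
$$\mu(|\cZ|\ge\delta'A/T)\le2\exp\big(-c\delta'^2a^2/(TM\eps)^2\big)\ .$$
If $\eps$ is small this is at most $2e^{-Sa^2}$, so the event that $|\cZ|$ ever
reaches $\delta'A/T$ is negligible.

For the last term, let $\cQ=C\sum_x(X_x^2+X_x^2\circ r_x^{-1})$.  If the
constant is large enough, then for every $u\in L^2(\mu)$,
$$|\mu(u^2\cX)|=\Big|\sum_x\mu\big(X_x\,(u+u\circ r_x)\,\nabla_xu\big)\Big|
\le\cE(u)^{1/2}\mu(u^2\cQ)^{1/2}\ .$$
So for every real $\theta$ the bounded self-adjoint operator
$\cL+\theta\cX-\theta^2\cQ/4$ is nonpositive, and the Feynman-Kac formula gives
\begin{equation}\label{eq:fk}
E_\mu\exp\int_0^t\big(\theta\cX-\theta^2\cQ/4\big)\,ds\le1\ .
\end{equation}
We have $\mu(\cQ)\le C_0\eps^2n$, where $C_0$ depends only on $\beta$ and
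$\varphi$.  By \eqref{eq:bern}, $\mu(\cQ>2C_0\eps^2n)\le2e^{-c'n}$, and
$c'n\ge Sa^2$ if $\rho$ is small.  So outside a negligible event,
$\cQ\le2C_0\eps^2n$ up to time $Tn^2$.  Optimizing $\theta$ in \eqref{eq:fk},
for each $t\le Tn^2$,
$$P_\mu\Big[\Big|\int_0^t\cX\,ds\Big|\ge\delta'An
\text{ and }\cQ\le2C_0\eps^2n\text{ on }[0,t]\Big]
\le2\exp\Big(-\frac{\delta'^2a^2}{2C_0T\eps^2}\Big)\ .$$
For small $\eps$ this is at most $2e^{-Sa^2}$, so the union over integer $t$ is
negligible.  Since $|\cX|/n\le C'$, other values of $t$ add at most $C'$ to the
last term of \eqref{eq:dynkin}.

Write $e(t)$ for the right-hand side of \eqref{eq:dynkin}.  Solving the linear
equation gives
$$|\Phi(t)-e^{-\gamma t}\Phi(0)|
=\Big|e(t)-\gamma\int_0^te^{-\gamma(t-s)}e(s)\,ds\Big|\le C\delta'A\ .$$
Now $\gamma n^2\to4\pi^2j^2D$, which is the decay rate of the corresponding
mode of $\psi$.  By \eqref{eq:init}, each mode of $\bar g(t)$ with $j<M$ is
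therefore within $C\delta'A$ of the same mode of $A\psi(\cdot/n,t/n^2)$.  So
the convolutions of these two functions with $k_M$ differ by at most
$CM\delta'A=C\delta A$.  The lemma follows from \eqref{eq:high} and
$|N|\le\delta'A$, and the total probability of failure is at most
$C'/a^2\le C'/\log^2n$.
\end{proof}

\section{Spectral gap and log-Sobolev inequalities}\label{sec:ineq}

It remains to prove \tref{gap}, which we used in \lref{flux}, and \lref{thin}.
In this section $\nu$ is the SOS distribution on paths $h_0,\dots,h_\ell$ with
fixed endpoints, possibly with a horizontal floor and ceiling.

\subsection{Moving an interval}

For a function $u$ and an internal site $x$, let
$$\cM_x(h)=\max|u(h\pm1_I)-u(h)|\ .$$
The maximum is over both signs and over the intervals $I$ of internal sites
that have $x$ as an endpoint, subject to $h\pm1_I$ being a legal path.  An empty
maximum is $0$.

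\begin{lemma}\label{lem:interval}
$\nu(\cM_x^2)\le C\ell\,\cE(u)$.
\end{lemma}

\begin{proof}
Consider raising an interval $[x,z]$; the other three cases are the same.
Raise the sites one at a time, from left to right.  The intermediate paths are
legal, and they do not depend on $z$.  So
$$\max_z|u(h+1_{[x,z]})-u(h)|^2
\le\ell\sum_{y\ge x}\big(\nabla_yu(h+1_{[x,y-1]})\big)^2\ ,$$
with illegal terms omitted.  For each $y$ the map $h\mapsto h+1_{[x,y-1]}$ is
injective, and it changes the weight by a factor of at most $q^{-2}$.
\end{proof}

\subsection{Paths without walls}

For earlier estimates of the spectral gap with unbounded heights, see
\citet{posta} and \citet{cmt}.  We derive the form that we need from the
lattice path chain.

\begin{theorem}\label{thm:gap}
If there is no floor or ceiling and $|h_\ell-h_0|\le\ell$, then
$\Var(u)\le C\ell^2\cE(u)$ for every bounded $u$.
\end{theorem}

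\begin{proof}
We may assume that $\ell\ge2$ and $N=h_\ell-h_0\ge0$.  Write
$\eta_x=\mathsf a_x-\mathsf b_x$, where the $\mathsf a_x$ and $\mathsf b_x$ are
independent and equal $k\ge0$ with probability $(1-q)q^k$, and condition on
$\sum\eta_x=N$.  The law $p$ of $\sum\mathsf b_x$ then satisfies
$$\frac{p(k+1)}{p(k)}=q^2\,\frac{k+\ell}{k+1}\cdot\frac{k+N+\ell}{k+N+1}\ .$$
This ratio is decreasing, it is at most $q$ for $k\ge C_1\ell$, and its
logarithm drops by at least $c/\ell$ per step for $k\le2C_1\ell$.  So $p$ is
log-concave, with mean and variance at most $C\ell$.  For such a law the
smaller of $p([0,k])$ and $p([k+1,\infty))$ is at most
$C\sqrt\ell\min(p(k),p(k+1))$, and Cheeger's inequality gives
\begin{equation}\label{eq:cheeger}
\Var_p(f)\le C\ell\sum_k\min\big(p(k),p(k+1)\big)\,\big(f(k+1)-f(k)\big)^2\ .
\end{equation}

Let $E_k$ denote expectation given $\sum\mathsf b_x=k$, and let $\bar u(k)$ and
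$s(k)$ be the mean and standard deviation of $u$ under $E_k$.  Under $E_k$ the
vectors $\mathsf a$ and $\mathsf b$ are independent uniform compositions of
$k+N$ and $k$ into $\ell$ nonnegative parts.  A composition is a lattice path,
and a corner flip of either path changes $\eta$ by some $r_x^{\pm1}$.
\citet{wilson} showed that for lattice paths with $n$ steps, with each corner
flipping at rate $1/2$, the spectral gap is $1-\cos(\pi/n)$.  Hence
\begin{equation}\label{eq:level}
s(k)^2\le C(k+\ell)^2\sum_xE_k(\nabla_xu)^2\ .
\end{equation}

One step of P\'olya's urn turns a uniform composition of $k$ into a uniform
composition of $k+1$.  So we can couple $\eta$ under $E_k$ with $\eta'$ under
$E_{k+1}$ in such a way that $\eta'=\eta+e_x-e_y$ for some random $x$ and $y$.
Then $\eta+e_1-e_y=\eta'+e_1-e_x$, and therefore
$|u(\eta')-u(\eta)|\le\cM_1(\eta)+\cM_1(\eta')$.  It follows that both
$\bar u$ and $s$ change by at most
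$(E_k\cM_1^2)^{1/2}+(E_{k+1}\cM_1^2)^{1/2}$ from $k$ to $k+1$.  By
\eqref{eq:cheeger} and \lref{interval},
$$\Var_p(\bar u)+\Var_p(s)\le C\ell^2\cE(u)\ .$$
Choose $C_2$ with $p([0,C_2\ell])\ge1/2$.  Then by \eqref{eq:level},
$$p(s^2)\le C\Var_p(s)+C\,p\big(s^21_{[0,C_2\ell]}\big)\le C\ell^2\cE(u)\ .$$
Finally $\Var(u)=\Var_p(\bar u)+p(s^2)$.
\end{proof}

\subsection{Paths in a strip}

\begin{theorem}\label{thm:lsi}
If the floor and ceiling are at distance $H\ge1$, with the endpoints anywhere
between them, then $\Ent(u^2)\le C(\ell^2+H^3)\,\cE(u)$ for every $u$.
\end{theorem}

The proof is a recursion on the length, in the spirit of \citet{ly}.  We use
the following theorem of \citet{bobkov}: if a log-concave probability measure
on the line satisfies $E\,e^{(X-x_0)^2/\sigma^2}\le2$ for some $x_0$, then
$\Ent(f^2)\le C\sigma^2E[(f')^2]$ for every Lipschitz $f$, with $C$ an absolute
constant.

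\begin{proof}
Let $\Lambda(\ell)$ be the best constant for length $\ell$, maximized over the
endpoints, so that $\Lambda(1)=0$.  For $\ell\ge2$ let
$x=\lfloor\ell/2\rfloor$, let $p$ be the law of $h_x$, and let
$f(j)=\nu(u^2\mid h_x=j)^{1/2}$.  Given $h_x$ the two halves of the path are
independent, so by tensorization
\begin{equation}\label{eq:split}
\Ent(u^2)\le\max\big(\Lambda(x),\Lambda(\ell-x)\big)\,\cE(u)+\Ent_p(f^2)\ .
\end{equation}

Log-concavity of sequences is preserved by convolution, by products, and by
restriction to an interval.  So the total weight of the legal paths from a
given site to an endpoint is a log-concave function of the starting height, and
$p$ is log-concave.  Raising $h_x$ alone shows that consecutive values of $p$
within the strip differ by a factor of at most $q^{-2}$.

Put $\sigma^2=\ell$ if $\ell\ge H$, and $\sigma^2=H^2$ otherwise.  Let $j_0$ be
the height at $x$ of the chord joining the endpoints.  We claim that
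$p(|j-j_0|\ge s)\le Ce^{-cs^2/\sigma^2}$ for all $s\ge0$.  This is trivial
unless $s\le H\le\ell$ and $\ell$ is large.  In that case, removing the ceiling
and raising both endpoints by $\lceil C\sqrt\ell\rceil$ raises the path
stochastically.  By \eqref{eq:bridge} the raised bridge, if it had no floor,
would stay above the floor with probability at least $1/2$.  So
\eqref{eq:bridge} bounds the upper tail.  The lower tail is symmetric.

Interpolate $\log p$ linearly and normalize, to get a log-concave density that
is comparable to $p(j)$ on $[j,j+1]$.  Extend $f$ to be constant within $1/4$
of each integer and linear in between.  The entropy of $f^2$ is the infimum
over $y>0$ of the mean of the nonnegative function $f^2\log(f^2/y)-f^2+y$, so
$\Ent_p(f^2)$ is at most $C$ times the entropy of the extension.  Bobkov's
theorem now gives
\begin{equation}\label{eq:onedim}
\Ent_p(f^2)\le C\sigma^2\sum_jp(j)\big(f(j+1)-f(j)\big)^2\ ,
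\end{equation}
where $j$ and $j+1$ range over the strip.

We couple a path $h$ conditioned on $h_x=j$ with a path $h'$ conditioned on
$h'_x=j+1$, by generating the heights outward from $x$.  From height $i$ the
next height is $i'$ with probability proportional to $q^{|i'-i|}V(i')$, where
$V$ is log-concave and depends on the site.  Comparing likelihood ratios, the
next height from $i+1$ is stochastically at least the next height from $i$,
because $q^{|\cdot|}$ is log-concave.  It is stochastically at most one more
than that height, because $V$ is log-concave.  So under the quantile coupling
the difference stays in $\{0,1\}$, and once it is $0$ it remains $0$.  Thus
$h'=h+1_{[y,z]}$ for some random $y\le x\le z$.

Since $h+1_{[x,z]}=h'-1_{[y,x-1]}$, we have
$|u(h')-u(h)|\le\cM_x(h)+\cM_{x-1}(h')$, where $\cM_0=0$.  By the triangle
inequality in $L^2$,
$$\big(f(j+1)-f(j)\big)^2
\le2\nu(\cM_x^2\mid h_x=j)+2\nu(\cM_{x-1}^2\mid h_x=j+1)\ .$$
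Combining this with \eqref{eq:split}, \eqref{eq:onedim}, and \lref{interval},
$$\Lambda(\ell)\le\max\big(\Lambda(x),\Lambda(\ell-x)\big)+C\ell\sigma^2\ .$$
When we iterate, the lengths decrease geometrically.  Those that are at least
$H$ contribute $O(\ell^2)$, and the rest contribute $O(H^3)$.
\end{proof}

\subsection{Mixing in a thin strip}\label{sec:thin}

Applied directly, \tref{lsi} would bound the mixing time in \lref{thin} by
$O(L^2\log L)$.  To gain an arbitrary constant factor we apply it first to
shorter pieces.

\begin{proof}[Proof of \lref{thin}]
The strip has height $H\le4A_*$, so $H^3=o(L^2)$.  Fix a large integer $K$, and
call the heights at the sites $\lfloor iL/K\rfloor$ the \emph{skeleton}.  We
claim that every skeleton in the strip has probability at least $e^{-b}$, where
$b=C'\log^4L$.

The level $A_*$ is at distance at least $A_*$ from both walls.  Run a walk with
$\mu$-distributed increments for $\ell$ steps, where $L/(3K)\le\ell\le L$, from
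a height $j$ in the strip.  By \eqref{eq:llt} it ends at $A_*$ with probability
at least $e^{-C'\log^4L}$.  Condition on this, and suppose that $j\le A_*$.
Some cyclic shift of the increments keeps the walk on or above its chord, so
the walk stays there with probability at least $1/\ell$.  By \eqref{eq:bridge}
it strays $A_*$ from the chord with probability $o(1/\ell)$.  So it stays in
the strip with probability at least $1/(2\ell)$.  The case $j>A_*$ is
symmetric, and so is travel from $A_*$ to $j$.  Joining $2K$ such pieces, we
find that the walk stays in the strip and has the prescribed skeleton with
probability at least $e^{-C'\log^4L}$.  Conditioning on staying in the strip
and ending at $0$ can only increase this probability, which proves the claim.

Given the skeleton, the $K$ pieces of the path are independent, and \tref{lsi}
applies to each.  By the claim, the conditional mean of $u^2$ given the
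skeleton is at most $e^b\nu(u^2)$, so its entropy is at most $b\,\nu(u^2)$.
Hence for large $L$,
$$\Ent(u^2)\le CK^{-2}L^2\,\cE(u)+b\,\nu(u^2)\ .$$
From any starting state $\log\|f_0\|_{L^2(\nu)}\le CL^2$.  By \eqref{eq:gross},
after time $CK^{-2}L^2\log L$ we have $\log\|f_t\|_{L^2(\nu)}\le C'\log^4L$.
Now apply \tref{lsi} to the whole path, and use \eqref{eq:gross} with
$\Lambda=CL^2$ and $b=0$.  After a further time $CL^2\log\log L$ we have
$\|f_t\|_{L^2(\nu)}=1+o(1)$, so the variation distance is $o(1)$.  The total
time is $(CK^{-2}+o(1))L^2\log L$, and $K$ is arbitrary.
\end{proof}

\section{Concluding remarks}\label{sec:conclude}

\nib
Our proof bounds the width of the cutoff window only by $o(L^2\log L)$.  We
expect the width to be of order $L^2$.  The main loss is in \lref{flux}, which
comes with no rate of convergence.

\nib
We have treated endpoints of equal height, and we have used repeatedly that a
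move changes the weight by a bounded factor.  That property fails for the
discrete Gaussian chain, whose weight is $\exp(-\beta\sum\eta_x^2)$.  We expect
\tref{main} to hold there too, with $D$ again given by \eqref{eq:D}, but
\lref{interval} would need a substitute.

\end{document}
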